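\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{numba}[theorem]{}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\sub}{\subseteq}
\newcommand{\idl}[1]{\langle #1\rangle}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ad}{ad}
\title{Finite groups of prime exponent have class linear in the number of generators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Kostrikin proved that the order of a finite $m$-generator group of prime exponent~$p$ is bounded in terms of $m$ and~$p$. For general~$p$, the known bounds are towers of exponentials in~$m$. We show that the nilpotency class is at most $Cm$ and the order at most $p^{C^m}$, where $C$ depends only on~$p$. For $p\geq5$, both bounds are sharp up to the value of~$C$. They follow from a polynomial identity for the enveloping algebras of $n$-Engel Lie algebras in characteristic $p>n$.
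\end{abstract}
{\bf Classification:} Primary 20F50; secondary 16R10, 17B30, 20D15, 20F40\\[2mm]
{\bf Key words:} restricted Burnside problem; Engel Lie algebra; polynomial identity; nilpotency class

\section{Introduction}

A Lie algebra $L$ is \emph{$n$-Engel} if $(\ad x)^n=0$ for all $x\in L$. Kostrikin showed that such an algebra is locally nilpotent in characteristic $p>n$, and deduced that there is a largest finite $m$-generator group $R(m,p)$ of prime exponent~$p$, see~\cite{Ko}. This paper determines how fast $R(m,p)$ grows with~$m$. The problem of finding a linear bound for its class, and the connection of that problem with polynomial identities, are discussed by Vaughan-Lee and Zel'manov in~\cite{VZ3}.

The class is at most~$3$ when $p\leq3$. For $p=5$, Higman~\cite{Hg} found a linear bound, which was improved to $6m$ in~\cite{HNV}. For $p=7$, Vaughan-Lee~\cite{V2} obtained the bound $51m^8$. For arbitrary~$p$, Adian and Razborov~\cite{AR} gave a primitive recursive bound. To our knowledge, the best general bounds are those of Vaughan-Lee and Zel'manov~\cite{VZ1,VZ2}, which are towers of $m$'s whose height grows with~$p$.

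\begin{thmintro}\label{thm:A}
For each prime $p$ there is a constant $C$ such that every finite $m$-generator group of exponent $p$ has class at most $Cm$ and order at most~$p^{C^m}$.
\end{thmintro}

For $p\geq5$, a theorem of Razmyslov gives lower bounds of the same form (Remark~\ref{rem:sharp}). Thus the class of $R(m,p)$ and $\log\log|R(m,p)|$ both grow linearly in~$m$.

A \emph{multilinear identity} of an associative algebra is a relation
\[
\sum_{\sigma\in S_d}e_\sigma\,\alpha_{\sigma(1)}\cdots\alpha_{\sigma(d)}=0,
\]
with scalars $e_\sigma$ not all zero, which holds for all elements $\alpha_1,\dots,\alpha_d$. An algebra having one is called \emph{PI}. We deduce Theorem~\ref{thm:A} from the following result.

\begin{thmintro}\label{thm:B}
Let $n<p$. Suppose that an associative algebra $R$ over a field of characteristic~$p$ is generated by a Lie subalgebra $L$ such that
\begin{equation}\label{eq:nil}
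x^n=0\quad\text{for all }x\in L.
\end{equation}
Then $R$ satisfies a multilinear identity which has coefficients in $\Fp$ and depends only on $n$ and~$p$.
\end{thmintro}

It follows that $m$-generator $n$-Engel Lie algebras of characteristic $p>n$ have class $O(m)$ (Proposition~\ref{prop:lie}). This was known when every element generates a nilpotent ideal of bounded class, {\it cf.\/}~\cite{dE}. Further consequences are given in Remarks~\ref{rem:comm} and~\ref{rem:abelian}.

The central step resembles the proof by Gl\"ockner and Willis that locally pro-$p$ contraction groups are nilpotent \cite[Section~4]{GW}. They treat a non-nilpotent algebra of operators by choosing a very long non-zero product. The operators are triangular with blocks of fixed size, so that this product vanishes on many diagonals, and commutation relations then turn it into a common null vector. We also use a long product $a$ as a common null vector, and put the action on the left ideal generated by~$a$ into triangular form. The Lie bracket takes the place of commutativity, and the nilpotency index of an ideal takes the place of the block size. No theorem of~\cite{GW} is needed.

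Several ideas are borrowed. That long commutators should generate nilpotent ideals is the guiding principle of \cite{Z0} in characteristic~$0$ and of \cite{V2} for $p=7$, and Proposition~\ref{prop:rad} is analogous to a theorem of Amitsur~\cite{Am} on nil rings. The extremal words in Lemma~\ref{lem:long} are patterned on Kemer polynomials, and the exchange of factors in Lemma~\ref{lem:exchange} on the method of Razmyslov and Zubrilin, see~\cite{KKR}. Lemma~\ref{lem:small} is a modular version of the closure properties of Schur-finite objects in~\cite{De}.

Associative algebras are taken to be unital, and $n<p$ throughout.

\section{Reduction of Theorem~\ref{thm:A} to Theorem~\ref{thm:B}}

We use the following published results.

\begin{numba}\label{KZ}
(Kostrikin, Zel'manov \cite{Ko,Z1,Z2}.) A finitely generated Lie algebra over a field is nilpotent if it is $s$-Engel for some~$s$.
\end{numba}

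\begin{numba}\label{height}
(Shirshov's height theorem, in the form due to Belov and Kharitonov~\cite{BK}.) For each $d$ there is $h(d)$ with the following property. In an $m$-generator algebra with a multilinear identity of degree~$d$, each word in the generators is a linear combination of words $w_1^{k_1}\cdots w_s^{k_s}$ of the same length, where $s\leq h(d)m$ and each $w_i$ has length at most~$d$.
\end{numba}

\begin{numba}\label{codim}
(Regev, Latyshev \cite{Re,La}.) In an algebra with a multilinear identity of degree~$d$, the rearrangements of a product of $N$ elements span a space of dimension at most~$d^{2N}$.
\end{numba}

\begin{numba}\label{MS}
(Magnus, Sanov; see \cite{V1}.) The Lie ring associated with the lower central series of a group of exponent $p$ is a $(p-1)$-Engel Lie algebra over~$\Fp$.
\end{numba}

By inclusion and exclusion, \eqref{eq:nil} implies that
\begin{equation}\label{eq:lin}
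\sum_{\sigma\in S_n}g_{\sigma(1)}\cdots g_{\sigma(n)}=0\quad\text{for all }g_1,\dots,g_n\in L.
\end{equation}
The converse holds because $n!$ is invertible. The next lemma is standard, {\it cf.\/}~\cite{Hi}.

\begin{lemma}\label{lem:basic}
Let $R$ and $L$ be as in Theorem~\ref{thm:B}.
\begin{itemize}
\item[\rm(a)] A product $g_1\cdots g_s$ of elements of $L$ is a linear combination of products of fewer than $n$ Lie monomials, each product using every $g_i$ exactly once.
\item[\rm(b)] There is $\nu=\nu(m,n,p)$ such that all words of length $\nu$ in any $m$ elements of $L$ vanish.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Interchanging two adjacent factors changes a product by the shorter product in which they are replaced by their bracket. By~\eqref{eq:lin}, $n!\,g_1\cdots g_n$ is therefore a combination of shorter products of Lie monomials. Now use induction on~$s$.

(b) It is enough to treat the universal case, in which $R$ is the free $\Fp$-algebra on $m$ generators modulo the $n$th powers of all Lie elements. Then $L$ is $(2n-1)$-Engel, and so has finite dimension by~\ref{KZ}. So has~$R$, by~(a). Engel's theorem, applied to the action of $L$ on $R$ by left multiplication, gives the claim.
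\end{proof}

\begin{proposition}\label{prop:lie}
There is $C=C(n,p)$ such that every $m$-generator $n$-Engel Lie algebra $L$ over a field of characteristic~$p$ has class at most $Cm$ and dimension at most~$C^m$.
\end{proposition}

\begin{proof}[Proof, assuming Theorem~\ref{thm:B}]
The algebra $R\sub\End(L)$ generated by $\ad L$ is generated by the $m$ operators which correspond to the generators of~$L$. It has a multilinear identity of degree $d=d(n,p)$. Every non-empty word $w$ of length at most $d$ in these operators satisfies $w^\nu=0$, where $\nu=\nu(d,n,p)$. By~\ref{height}, all words of length $N:=d\nu h(d)m$ vanish. Hence $L$ has class at most~$N$.

Words of length less than $N$ have at most $2^{N+m}$ different multidegrees. Thus \ref{codim} gives $\dim L\leq m\dim R\leq m\,2^{N+m}d^{2N}$.
\end{proof}

A finite $p$-group has the same class and order as its associated Lie ring, and generators of the group yield generators of the Lie ring. Theorem~\ref{thm:A} therefore follows from \ref{MS} and Proposition~\ref{prop:lie}.

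\begin{remark}\label{rem:sharp}
For $p\geq5$ there is a non-solvable locally finite group of exponent~$p$, by~\cite{Ra}. Hence, for each non-empty set $S$ of free generators of $R(m,p)$, the left-normed commutator $c_S$ of its elements is non-trivial. In particular the class is at least~$m$. List the sets $S$ in order of non-decreasing size. The retraction onto the subgroup generated by $S$ fixes $c_S$ and kills all later commutators, so $c_S$ is not in the subgroup which they generate. It follows that $|R(m,p)|\geq p^{2^m-1}$.
\end{remark}

\section{Generic algebras}

Let $F$ be the algebraic closure of $\Fp$ and $X=\{x_1,x_2,\dots\}$ a set of variables. Let $U$ be the free associative $F$-algebra on~$X$ modulo the $n$th powers of all Lie elements. As these relations are equivalent to~\eqref{eq:lin}, we have $U=U_0\otimes F$, where $U_0$ is defined in the same way over~$\Fp$.

To prove Theorem~\ref{thm:B}, \emph{it suffices to show that $U$ is PI}. Indeed, expanding the coefficients of an identity in an $\Fp$-basis of $F$ gives an identity of $U_0$ over~$\Fp$. In~$R$, this identity need only be checked on products of elements of~$L$, and any finitely many of these lie in a homomorphic image of the ring~$U_0$.

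\subsubsection*{Substitutions and prime ideals}

A \emph{substitution} is an endomorphism which sends each variable to a Lie element. A \emph{$T$-ideal} is an ideal invariant under all substitutions, and a \emph{generic algebra} is a quotient $A$ of $U$ by a $T$-ideal. We write $V$ for the Lie algebra generated by $X$ in~$A$, and $\idl f$ for the ideal $AfA$. Every map $X\to V$ extends to a substitution of~$A$. By Lemma~\ref{lem:basic}(a),
\begin{equation}\label{eq:length}
A=F+V+V^2+\dots+V^{n-1},
\end{equation}
where $V^j$ is spanned by the associative products of $j$ elements of~$V$.

For a finite set $Z\sub X$, a \emph{$Z$-ideal} is an ideal invariant under the substitutions that fix $Z$ pointwise. Every $T$-ideal is a $Z$-ideal, and so is $\idl f$ when $f$ involves only variables from~$Z$. A $T$-ideal generated by one element is also generated by one element as a $Z$-ideal: rename the variables of the generator so that they avoid~$Z$.

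Call $f_1,\dots,f_t$ \emph{separated} if they can be written so that no two share a variable outside~$Z$. By~\eqref{eq:length}, the product of the $Z$-ideals generated by such elements is generated, as a $Z$-ideal, by finitely many elements
\begin{equation}\label{eq:gens}
f_1u_1f_2\cdots u_{t-1}f_t,
\end{equation}
where the $u_i$ are words of length less than $n$ in distinct new variables. In particular, products of finitely generated $Z$-ideals are finitely generated.

A proper $Z$-ideal $P$ is \emph{prime} if it contains a product of two $Z$-ideals only when it contains one of them. In that case \eqref{eq:gens} shows that
\begin{equation}\label{eq:prime}
f_1Af_2\cdots Af_t\not\sub P\quad\text{whenever $f_1,\dots,f_t\notin P$ are separated.}
\end{equation}

\begin{lemma}\label{lem:prime}
Let $\mathcal S$ be a non-empty set of non-zero finitely generated $Z$-ideals such that the product of any two members contains a member. Then some prime $Z$-ideal contains no member of~$\mathcal S$.
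\end{lemma}

\begin{proof}
By finite generation and Zorn's lemma, there is a $Z$-ideal $P$ which is maximal among those containing no member of~$\mathcal S$. If $I$ and $J$ are $Z$-ideals not contained in~$P$, then $(I+P)(J+P)$ contains a member of~$\mathcal S$. Hence $IJ\not\sub P$.
\end{proof}

\subsubsection*{The radical}

Let $\Rad(A)$ be the sum of the nilpotent ideals of~$A$. It consists of those $f$ for which $\idl f$ is nilpotent. The next lemma, with $I=A$, shows that it is a $T$-ideal.

\begin{lemma}\label{lem:subst}
If $I$ is a $T$-ideal and $(\idl fI)^r=0$, then $(\idl{\theta(f)}I)^r=0$ for every substitution~$\theta$.
\end{lemma}

\begin{proof}
Given $u_1,\dots,u_r\in I$, rename their variables to obtain $u_1',\dots,u_r'\in I$ having no variable in common with~$f$. Then $fu_1'\cdots fu_r'=0$. Apply a substitution which agrees with $\theta$ on the variables of $f$ and undoes the renaming.
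\end{proof}

The following is a form of Kostrikin's theorem on abelian ideals. We derive it from local nilpotency.

\begin{lemma}\label{lem:nonzero}
If $V\neq0$, then $\Rad(A)\neq0$.
\end{lemma}

\begin{proof}
Let $D$ be the subalgebra generated by $x_1,\dots,x_n$, and $D_+$ the span of the non-empty words in them. By Lemma~\ref{lem:basic}(b), there is a longest non-zero word $a=a(x_1,\dots,x_n)$. Then $a\in D_+$ and $aD_+=D_+a=0$.

For $0\leq j\leq n$, let $B_j$ be the span of the elements
\[
b=a(v_1,\dots,v_j,x_{j+1},\dots,x_n),\qquad v_1,\dots,v_j\in V.
\]
Let $j<n$ and $v\in V$. In the equation $ax_{j+1}=0$, substitute $v_i$ for $x_i$ when $i\leq j$, and $x_{j+1}+\lambda v$ for $x_{j+1}$. Since $F$ is infinite, we may take the coefficient of~$\lambda$. This gives $bv+b'x_{j+1}=0$ with $b'\in B_{j+1}$, so $B_jV\sub B_{j+1}D_+$.

Moreover $DV\sub VD$, because $x_iv=vx_i+[x_i,v]$. By induction, $aV^j\sub B_jD_+$ for $1\leq j\leq n$. Now \eqref{eq:length} gives $aAa=0$.
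\end{proof}

\subsubsection*{Modules for the symmetric groups}

Consider sequences $(M_N)_{N\geq0}$ in which $M_N$ is an $FS_N$-module, possibly of infinite dimension. Call the sequence \emph{small} if, for some~$K$, every simple subquotient of every $M_N$ has dimension at most~$K^N$.

\begin{lemma}\label{lem:small}
\begin{itemize}
\item[\rm(a)] If some non-zero $e\in FS_d$ annihilates $M_N$ for all $N\geq d$, then $(M_N)$ is small.
\item[\rm(b)] If $(M_N)$ and $(M_N')$ are small, then so are the sequences with terms
\[
M_N\otimes M_N',\qquad \End_F(M_N),\qquad
\bigoplus_{i+j=N}\Ind_{S_i\times S_j}^{S_N}(M_i\boxtimes M_j').
\]
\item[\rm(c)] If $(M_N)$ is small, then for some $N\geq2$ a non-zero element of $FS_N$ annihilates~$M_N$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We follow Latyshev's argument. Suppose that $\pi\in S_N$ is decreasing on a set $J$ of $d$ positions. The ideal of $FS_N$ generated by $e$ has an element which is supported on the permutations of $J$ and has coefficient~$1$ at the identity. Multiplying $\pi$ by it expresses $\pi$, modulo this ideal, through lexicographically smaller permutations. The quotient algebra is thus spanned by permutations with no decreasing subsequence of length~$d$. Such a permutation is a union of fewer than $d$ increasing subsequences, and so is determined by a $d$-colouring of its positions and one of its values. The quotient, and hence each of its simple modules, has dimension at most~$d^{2N}$.

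(b) Every $FS_N$-module has a finite filtration whose factors have the form $W\otimes S$, where $S$ is simple and $W$ is a trivial module. It therefore suffices to bound the dimensions obtained from simple modules. These are at most $K^{2N}$, $K^{2N}$ and $(2K)^N$ respectively.

(c) The partition $((p-1)t,(p-1)(t-1),\dots,p-1)$ of $N=(p-1)t(t+1)/2$ has first-column hook lengths $pt-1,\dots,2p-1,p-1$. It is a $p$-core, so its Specht module $S$ is simple over~$F$, see~\cite{JK}. The hook formula gives
\[
\dim S\geq N!/(pt)^N\geq (N/(3pt))^N,
\]
which exceeds $K^N$ for large~$t$. Then $S$ is not a subquotient of $M_N$, and a primitive idempotent belonging to $S$ annihilates~$M_N$.
\end{proof}

\section{Proof of Theorem~\ref{thm:B}}

The proof has four steps. The first two establish the next proposition. The third uses it to find a left ideal whose tensor powers are small in a suitable sense, and the fourth passes from that left ideal to the whole algebra.

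\begin{proposition}\label{prop:rad}
For every generic algebra $A$, there is $k$ such that $x_1\cdots x_k\in\Rad(A)$.
\end{proposition}

Suppose that this is false. For given $k$ and~$r$, the ideal $\idl{x_1\cdots x_k}^r$ lies in a $T$-ideal as soon as finitely many of its elements do, by~\eqref{eq:gens}. Zorn's lemma thus gives a counterexample $A$ whose quotients by non-zero $T$-ideals all satisfy the proposition. By Lemma~\ref{lem:nonzero}, the algebra $\bar A:=A/\Rad(A)$ is such a quotient. On the other hand, no product $x_1\cdots x_k$ vanishes in~$\bar A$.

\subsubsection*{A long product annihilated by the generators}

\begin{lemma}\label{lem:long}
There are an integer $r\geq1$, a finite set $Z\sub X$, a prime $Z$-ideal $P$, a subspace $Y$ of the Lie algebra generated by~$Z$, and an element $a\notin P$ with the following properties. Here $D$ is the subalgebra generated by~$Z$, and $\fa=DYD$.
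\begin{itemize}
\item[\rm(i)] $za\in P$ for all $z\in Z$;
\item[\rm(ii)] $\idl{\eta va}^r\sub P$ for all $\eta\in Y$ and $v\in V$;
\item[\rm(iii)] $a\in\fa^{n^2r}$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{A linear family.} Let $k\geq1$ be least such that the left-normed commutator $[x_1,\dots,x_k]$ belongs to $\Rad(\bar A)$. If $k=1$, put $\phi(y)=y$. Otherwise put $\phi(y)=[b,y]$, where $b=[x_1,\dots,x_{k-1}]$. By Lemma~\ref{lem:subst}, the elements $\phi(y)$ generate nilpotent ideals of $\bar A$ of bounded index.

The ideal of $\bar A$ generated by all of $\phi(V)$ is not nilpotent. For $k=1$ this was noted above. For $k>1$, the element $b$ is central modulo this ideal and $b^n=0$. Nilpotency of the ideal would thus give $b\in\Rad(\bar A)$, contrary to the choice of~$k$.

\emph{Extremal words.} Split the variables other than $x_1,\dots,x_{k-1}$ into two infinite sets $\{y_i\}$ and $\{z_j\}$. Consider formal words in the \emph{marked letters} $\eta_i=\phi(y_i)$ and the \emph{plain letters}~$z_j$. Say that a word \emph{survives} if its value in $\bar A$ is non-zero. By what was just shown, surviving words may contain arbitrarily many distinct marked letters, while the multiplicity of a marked letter in them is bounded.

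Let $c\geq1$ be the largest integer such that surviving words may contain arbitrarily many marked letters of multiplicity~$c$. The \emph{excess} of a word is $\sum_i\max(0,m_i-c)$, where $m_i$ is the multiplicity of~$\eta_i$. It is bounded on surviving words, by the choice of~$c$. Let $e$ be the largest integer such that surviving words of excess $e$ may contain arbitrarily many marked letters of multiplicity~$c$. Then there is $s$ such that
\begin{quote}
$(*)$\quad no word survives if it has excess greater than $e$ and at least $s$ marked letters of multiplicity~$c$.
\end{quote}

Put $\ell=e(c+1)+(s+1)c$. Up to renaming letters, there are finitely many words of length at most $n(\ell+2)$. We can therefore choose $r\geq2$ such that $\idl f^r=0$ in~$A$ for every such word $f$ which does not survive. Only now do we fix $M:=n^2r$. Choose a surviving word $w$ of excess $e$ in which $\eta_1,\dots,\eta_{M+s}$ all have multiplicity~$c$.

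\emph{Shortening.} In $w$, keep the occurrences of $\eta_1$, of $\eta_{M+1},\dots,\eta_{M+s}$, and of the marked letters of multiplicity greater than~$c$. There are at most $\ell$ of these occurrences. Apply Lemma~\ref{lem:basic}(a) to each of the at most $\ell+1$ remaining segments, expand, and select a term $w'\notin\Rad(A)$. This term has two descriptions:
\begin{itemize}
\item it is a linear combination of rearrangements of $w$;
\item it arises from a word $w_0$, made of the kept letters and at most $(\ell+1)(n-1)$ distinct plain letters, by substituting elements of $V$ for the plain letters.
\end{itemize}

Let $\SL_M(F)$ act by linear substitutions on $y_1,\dots,y_M$. The substitution $y_i\mapsto y_i+\lambda y_j$, with $i\ne j$, changes each rearrangement of $w$ by a combination of words in which $\eta_j$ has multiplicity greater than~$c$. These words have excess greater than~$e$, and do not survive by~$(*)$. As such substitutions generate the group,
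\begin{equation}\label{eq:SL}
g(w')-w'\in\Rad(A)\quad\text{for all }g\in\SL_M(F).
\end{equation}

\emph{The element $a$.} Let $Z$ consist of $x_1,\dots,x_{k-1}$ and the variables in~$w$, and let $Y$ be the span of $\eta_1,\dots,\eta_M$. By Lemma~\ref{lem:basic}(b), there is a longest word $u$ in $Z$ with $uw'\notin\Rad(A)$. By Lemma~\ref{lem:basic}(a), there is a product $u'$ of fewer than $n$ Lie monomials in~$Z$, of the same total degree as~$u$, such that
\[
a:=u'w'\notin\Rad(A).
\]
Then $Za\sub\Rad(A)$ by the maximality of~$u$. Also $a\in\fa^M$, which is~(iii). Lemma~\ref{lem:prime}, applied to the powers of $\idl a$, gives a prime $Z$-ideal $P$ with $a\notin P$. Each element of $D\cap\Rad(A)$ generates a nilpotent $Z$-ideal and so belongs to~$P$. This proves~(i).

For (ii), let $0\neq\eta\in Y$ and choose $g\in\SL_M(F)$ with $g(\eta_1)=\eta$. By~\eqref{eq:SL},
\[
\eta va\equiv g(\eta_1)\,v\,u'\,g(w')\pmod P.
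\]
The right side is a substitution instance of a word $\eta_1u_0w_0$, where $u_0$ consists of at most $n$ new plain letters. This word has length at most $n(\ell+2)$, excess $e+1$, and $s$ marked letters of multiplicity~$c$. It does not survive, by~$(*)$. The choice of $r$ and Lemma~\ref{lem:subst} now give~(ii).
\end{proof}

\subsubsection*{The triangular form}

Keep the notation of Lemma~\ref{lem:long}. By~(i), if $g\in Z\cup Y$ and $v_1,\dots,v_j\in V$, then
\begin{equation}\label{eq:derive}
g\,v_1\cdots v_ja\equiv\sum_{i=1}^jv_1\cdots[g,v_i]\cdots v_ja\pmod P.
\end{equation}
Hence the images $Q_j$ of $Fa+Va+\dots+V^ja$ in $A/P$ form an increasing sequence of left $D$-modules. The next lemma shows that $r$ serves as the size of the first diagonal block.

\begin{lemma}\label{lem:block}
We have $\fa^rVa\sub P$.
\end{lemma}

\begin{proof}
Suppose not. Since $\fa$ is nilpotent, there is a largest $t\geq r$ with $\fa^tVa\not\sub P$. As $P$ is a $Z$-ideal, there are $u_i\in D$ and $\xi_i\in Y$ such that
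\[
u_0\xi_1u_1\cdots\xi_tu_t\,xa\notin P
\]
for every variable $x\notin Z$. Write $u_0\xi_1\cdots\xi_tu_t=p_i\xi_iq_i$, where $p_i\in\fa^{i-1}$ and $q_i\in\fa^{t-i}$, with $\fa^0=D$. Take distinct variables $v_1,\dots,v_t\notin Z$. For each~$i$, the elements $\eta\in Y$ with $p_i\eta q_iv_ia\in P$ form a proper subspace. As $F$ is infinite, some $\eta$ lies in none of these subspaces. The matrix with entries
\[
f_{ij}:=p_i\eta q_jv_ja\in\fa^{t+i-j}Va
\]
is then triangular modulo~$P$, with non-zero diagonal: $f_{ij}\in P$ for $j<i$, and $f_{ii}\notin P$.

Let $\lambda_1,\dots,\lambda_t\in F$. By~\eqref{eq:derive}, there is $v\in V$ with $va\equiv\sum_j\lambda_jq_jv_ja$. Thus $\sum_j\lambda_jf_{ij}\equiv p_i\eta va$ for every~$i$. Since $t\geq r$, property~(ii) gives
\[
\Bigl(\sum_j\lambda_jf_{1j}\Bigr)h_1\Bigl(\sum_j\lambda_jf_{2j}\Bigr)h_2\cdots h_{t-1}\Bigl(\sum_j\lambda_jf_{tj}\Bigr)\in P
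\]
for all $h_1,\dots,h_{t-1}\in A$. Take the coefficient of $\lambda_1\cdots\lambda_t$. By triangularity only the diagonal contributes, and so $f_{11}Af_{22}\cdots Af_{tt}\sub P$. The $f_{ii}$ are separated, so this contradicts~\eqref{eq:prime}.
\end{proof}

\begin{lemma}\label{lem:layers}
For $j\geq1$ we have $\fa^{jr}Q_j\sub Q_{j-1}$.
\end{lemma}

\begin{proof}
The space $\fa^{jr}$ is spanned by products of elements of $Z\cup Y$ having at least $jr$ factors in~$Y$. Apply such a product to $v_1\cdots v_ja$ by means of~\eqref{eq:derive}. The result is a sum of terms $v_1'\cdots v_j'a$ in which the factors of the product are distributed among the $v_i$ as iterated brackets. In each term, some $v_i$ receives at least $r$ factors from~$Y$. By \eqref{eq:derive} and Lemma~\ref{lem:block}, we then have $v_i'a\in\fa^rVa+P=P$. Modulo $Q_{j-1}$ the elements $v_1',\dots,v_j'$ may be reordered, and moving $v_i'$ next to $a$ shows that the term lies in~$Q_{j-1}$.
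\end{proof}

We also have $\fa Q_0=0$, and $Q_{n-1}$ is the image of $Aa$ by~\eqref{eq:length}. Since $1+\sum_{j<n}jr\leq n^2r$, it follows that $\fa^{n^2r}Aa\sub P$. Now (iii) gives $aAa\sub P$, contrary to~\eqref{eq:prime}. Proposition~\ref{prop:rad} is proved.

\subsubsection*{A small left ideal}

Suppose now that $U$ is not PI. By~\eqref{eq:length}, a given multilinear identity holds in a generic algebra as soon as it holds on finitely many tuples of words in distinct variables. Zorn's lemma therefore gives a generic algebra $A$ which is not PI, although all its quotients by non-zero $T$-ideals are. If $I$ and $J$ are non-zero $T$-ideals of~$A$, then $IJ\neq0$. For otherwise the product of identities of $A/I$ and $A/J$, in disjoint variables, would be an identity of~$A$.

We choose $k,r,a,Z$ and $P$ afresh. By Proposition~\ref{prop:rad}, there is a least $k\geq0$ such that $(\idl{x_1\cdots x_k}I)^r=0$ for some non-zero $T$-ideal $I$ and some $r\geq1$. Fix $I$ and~$r$. Since $I^r\neq0$, we have $k\geq1$. Put $a=x_2\cdots x_k$ and $Z=\{x_2,\dots,x_k\}$, so that $a=1$ if $k=1$. By Lemma~\ref{lem:subst},
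\begin{equation}\label{eq:va}
(\idl{va}I)^r=0\quad\text{for all }v\in V.
\end{equation}

Consider the ideals $(\idl aJ)^N$, where $N\geq1$ and $J$ is a non-zero $T$-ideal with one generator. They are non-zero by the minimality of~$k$. As non-zero $T$-ideals have non-zero intersection, Lemma~\ref{lem:prime} applies to them. It gives a prime $Z$-ideal $P$ which contains neither $a$ nor any non-zero $T$-ideal.

For $u=(u_1,\dots,u_{N-1})$ with entries in~$I$, define a linear map $\mu_u\colon A^{\otimes N}\to A$ by
\[
\mu_u(\alpha_1\otimes\dots\otimes\alpha_N)=\alpha_1u_1\alpha_2\cdots u_{N-1}\alpha_N.
\]
Call $\tau\in A^{\otimes N}$ \emph{null} if $\mu_u(\sigma\tau)\in P$ for all $u$ and all $\sigma\in S_N$. Since $I$ and $P$ are ideals, a null tensor stays null when a further factor is tensored on, or when one position is multiplied on the left by an element of~$A$. Let $M_N$ be the $FS_N$-module $(Aa)^{\otimes N}$ modulo its null tensors.

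\begin{lemma}\label{lem:Msmall}
The sequence $(M_N)$ is small.
\end{lemma}

\begin{proof}
Let $s$ be the sum of the elements of $S_{r+1}$. By~\eqref{eq:va}, $(va)^{\otimes(r+1)}$ is null for every $v\in V$. Linearizing shows that
\begin{equation}\label{eq:sym}
s(v_1a\otimes\dots\otimes v_{r+1}a)\quad\text{is null for all }v_1,\dots,v_{r+1}\in V.
\end{equation}
For $N>r$, let $E_N$ be the largest quotient module of $V^{\otimes N}$ annihilated by~$s$. For $N\leq r$, let $E_N=V^{\otimes N}$. The sequence $(E_N)$ is small by Lemma~\ref{lem:small}(a).

By~\eqref{eq:length}, $M_N$ is spanned by tensors whose factors have the form $v_1\cdots v_ja$ with $0\leq j<n$. Filter it by the sum of the numbers~$j$. The associated graded module is a quotient of
\[
\bigoplus_{N_0+\dots+N_{n-1}=N}\Ind_{S_{N_0}\times\dots\times S_{N_{n-1}}}^{S_N}\bigl(W_0\boxtimes\dots\boxtimes W_{n-1}\bigr),
\qquad W_j=(V^{\otimes N_j})^{\otimes j}.
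\]
Here $N_j$ counts the factors of length~$j$, and the $l$th copy of $V^{\otimes N_j}$ in $W_j$ records their $l$th letters.

Suppose that we symmetrize the $l$th letters of $r+1$ factors of length~$j$. In the graded module these letters may first be moved next to~$a$, so the result is zero by~\eqref{eq:sym}. Hence $W_j$ may be replaced by $E_{N_j}^{\otimes j}$, and the claim follows from Lemma~\ref{lem:small}(b).
\end{proof}

\subsubsection*{From the left ideal to the algebra}

\begin{lemma}\label{lem:exchange}
There are $G\in A\setminus P$ and finitely many $g_l,g_l'\in A$ and $b_l\in Aa$ such that
\begin{equation}\label{eq:exchange}
G\,u\,b\equiv\sum_l g_l\,b\,g_l'\,u\,b_l\pmod P\qquad\text{for all }u\in I,\ b\in Aa.
\end{equation}
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:Msmall} and~\ref{lem:small}(c), there is a least $d\geq1$ such that some non-zero $e\in FS_d$ annihilates~$M_d$. As $a\notin P$, we have $d\geq2$. After multiplying $e$ by a permutation, we may assume that its part $e_0$ supported on $S_{d-1}$ is non-zero. By the minimality of~$d$, there is a pure tensor $\tau\in(Aa)^{\otimes(d-1)}$ such that $e_0\tau$ is not null. Thus $G:=\mu_{u'}(\pi e_0\tau)\notin P$ for some $\pi\in S_{d-1}$ and some tuple~$u'$.

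Apply $\mu_{(u',u)}$ to the null tensor $\pi e(\tau\otimes b)$. The terms from $e_0$ contribute $Gub$. In every other term, the last position is occupied by a factor of $\tau$ and $b$ occurs earlier. This is~\eqref{eq:exchange}.
\end{proof}

Left multiplication in each position defines an $S_N$-equivariant linear map $A^{\otimes N}\to\End_F(M_N)$. By Lemma~\ref{lem:Msmall} and Lemma~\ref{lem:small}(b) and~(c), there is $N\geq2$ for which a non-zero element of $FS_N$ annihilates $\End_F(M_N)$. Hence there are scalars $e_\sigma$, not all zero, such that
\begin{equation}\label{eq:parallel}
\sum_{\sigma\in S_N}e_\sigma\,\alpha_{\sigma(1)}m_1\otimes\dots\otimes\alpha_{\sigma(N)}m_N\quad\text{is null}
\end{equation}
for all $\alpha_i\in A$ and $m_i\in Aa$. Put
\[
f(\alpha)=\sum_{\sigma\in S_N}e_\sigma\,\alpha_{\sigma(1)}\cdots\alpha_{\sigma(N)}.
\]

Let $G_1,\dots,G_{N-1}$ be separated copies of~$G$, obtained by renaming variables outside~$Z$. Each lies outside $P$ and satisfies a relation of the form~\eqref{eq:exchange}. For $u_i\in I$ and $b\in Aa$, consider
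\[
G_1u_1G_2u_2\cdots G_{N-1}u_{N-1}\,\alpha_1\cdots\alpha_Nb.
\]
Apply \eqref{eq:exchange} to $G_1$ and the final factor $\alpha_Nb$, noting that everything between them lies in~$I$. Each resulting term ends in some $\alpha_{N-1}b_l$. Apply \eqref{eq:exchange} to $G_2$ and this factor, and continue. After $N-1$ steps the product is congruent modulo $P$ to a finite sum of terms
\[
h_0(\alpha_Nm_N)h_1(\alpha_{N-1}m_{N-1})\cdots h_{N-1}(\alpha_1m_1),
\]
where $h_0\in A$, $h_1,\dots,h_{N-1}\in I$ and $m_1,\dots,m_N\in Aa$ do not depend on the~$\alpha_i$. Permute the $\alpha_i$, sum with the coefficients $e_\sigma$, and use~\eqref{eq:parallel} on each term. We obtain
\begin{equation}\label{eq:last}
G_1IG_2I\cdots G_{N-1}I\,f(\alpha)\,Aa\sub P\quad\text{for all }\alpha\in A^N.
\end{equation}

Since $A$ is not PI, there is $\alpha$ with $f(\alpha)\neq0$. Choose also non-zero elements $u_1,\dots,u_{N-1}\in I$. By renaming variables, we may arrange that $f(\alpha)$ and the $u_i$ share no variable with each other, with the~$G_i$, or with~$Z$. None of them belongs to~$P$, because the $Z$-ideal generated by each is a non-zero $T$-ideal. Thus
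\[
G_1,\ u_1,\ \dots,\ G_{N-1},\ u_{N-1},\ f(\alpha),\ a
\]
are separated and lie outside~$P$, and \eqref{eq:last} contradicts~\eqref{eq:prime}. Hence $U$ is PI. This proves Theorem~\ref{thm:B}, and with it Theorem~\ref{thm:A}.\qed

\begin{remark}
The proof gives no explicit value for the constant $C$ in Theorem~\ref{thm:A}. It settles the growth in $m$ for fixed~$p$, and does not improve the known bounds for fixed $m$ as $p$ grows.
\end{remark}

\begin{remark}
Theorem~\ref{thm:A} fails for general prime-power exponents. The group $C_p\wr(C_p\wr C_p^m)$ has $m+2$ generators and exponent~$p^3$. It contains $C_p\wr E$ with $E$ elementary abelian of rank~$p^m$, and so has class greater than~$p^m$.
\end{remark}

\begin{remark}\label{rem:comm}
Proposition~\ref{prop:rad}, applied to~$U$, gives integers $k$ and $r$ depending only on $n$ and $p$ with the following property. In any $n$-Engel Lie algebra of characteristic $p>n$, every commutator $[a_1,\dots,a_k]$ generates an ideal of class at most~$r$. In particular, such an algebra is nilpotent modulo the sum of its nilpotent ideals.
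\end{remark}

\begin{remark}\label{rem:abelian}
Define group words by $c_0=x_0$ and $c_{j+1}=[c_j,c_j^{x_{j+1}}]$. Then $c_j$ involves $j+1$ variables and lies in term $2^j$ of the lower central series. By Theorem~\ref{thm:A}, it is a law in all locally finite groups of exponent $p$ once $2^j>C(j+1)$. In a non-trivial such group, a non-trivial value of the last $c_j$ which is not a law commutes with all its conjugates. Hence every non-trivial locally finite group of prime exponent has a non-trivial abelian normal subgroup.
\end{remark}

\begin{thebibliography}{99}\small
\bibitem{AR} S.\,I. Adian and A.\,A. Razborov, \emph{Periodic groups and Lie algebras}, Russian Math. Surveys {\bf 42}:2 (1987), 1--81.
\bibitem{Am} S.\,A. Amitsur, \emph{Nil PI-rings}, Proc. Amer. Math. Soc. {\bf 2} (1951), 538--540.
\bibitem{BK} A.\,Ya. Belov and M.\,I. Kharitonov, \emph{Subexponential estimates in Shirshov's theorem on height}, Sb. Math. {\bf 203} (2012), 534--553.
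\bibitem{dE} C. d'Elb\'ee, \emph{Wilson conjecture for omega-categorical Lie algebras, the case 4-Engel characteristic 3}, arXiv:2411.00667.
\bibitem{De} P. Deligne, \emph{Cat\'egories tensorielles}, Mosc. Math. J. {\bf 2} (2002), 227--248.
\bibitem{GW} H. Gl\"ockner and G.\,A. Willis, \emph{Locally pro-$p$ contraction groups are nilpotent}, J. Reine Angew. Math. {\bf 781} (2021), 85--103.
\bibitem{HNV} G. Havas, M.\,F. Newman and M.\,R. Vaughan-Lee, \emph{A nilpotent quotient algorithm for graded Lie rings}, J. Symbolic Comput. {\bf 9} (1990), 653--664.
\bibitem{Hi} P.\,J. Higgins, \emph{Lie rings satisfying the Engel condition}, Proc. Cambridge Philos. Soc. {\bf 50} (1954), 8--15.
\bibitem{Hg} G. Higman, \emph{On finite groups of exponent five}, Proc. Cambridge Philos. Soc. {\bf 52} (1956), 381--390.
\bibitem{JK} G. James and A. Kerber, \emph{The Representation Theory of the Symmetric Group}, Addison-Wesley, 1981.
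\bibitem{KKR} A. Kanel-Belov, Y. Karasik and L.\,H. Rowen, \emph{Computational Aspects of Polynomial Identities}, Vol.~I, 2nd ed., CRC Press, 2016.
\bibitem{Ko} A.\,I. Kostrikin, \emph{Around Burnside}, Springer, 1990.
\bibitem{La} V.\,N. Latyshev, \emph{On Regev's theorem on identities in a tensor product of PI-algebras}, Uspekhi Mat. Nauk {\bf 27}:4 (1972), 213--214.
\bibitem{Ra} Yu.\,P. Razmyslov, \emph{On Engel Lie algebras}, Algebra and Logic {\bf 10} (1971), 21--29.
\bibitem{Re} A. Regev, \emph{Existence of identities in $A\otimes B$}, Israel J. Math. {\bf 11} (1972), 131--152.
\bibitem{V1} M. Vaughan-Lee, \emph{The Restricted Burnside Problem}, 2nd ed., Oxford Univ. Press, 1993.
\bibitem{V2} M. Vaughan-Lee, \emph{The nilpotency class of finite groups of exponent $p$}, Trans. Amer. Math. Soc. {\bf 346} (1994), 617--640.
\bibitem{VZ1} M. Vaughan-Lee and E.\,I. Zel'manov, \emph{Upper bounds in the restricted Burnside problem}, J. Algebra {\bf 162} (1993), 107--145.
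\bibitem{VZ2} M. Vaughan-Lee and E.\,I. Zel'manov, \emph{Upper bounds in the restricted Burnside problem II}, Internat. J. Algebra Comput. {\bf 6} (1996), 735--744.
\bibitem{VZ3} M. Vaughan-Lee and E.\,I. Zel'manov, \emph{Bounds in the restricted Burnside problem}, J. Austral. Math. Soc. Ser.~A {\bf 67} (1999), 261--271.
\bibitem{Z0} E.\,I. Zel'manov, \emph{Engel Lie algebras}, Siberian Math. J. {\bf 29} (1988), 777--781.
\bibitem{Z1} E.\,I. Zel'manov, \emph{Solution of the restricted Burnside problem for groups of odd exponent}, Math. USSR-Izv. {\bf 36} (1991), 41--60.
\bibitem{Z2} E.\,I. Zel'manov, \emph{A solution of the restricted Burnside problem for 2-groups}, Math. USSR-Sb. {\bf 72} (1992), 543--565.
\end{thebibliography}
\end{document}
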